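\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{\scshape Theorem}
\newtheorem{proposition}{\scshape Proposition}
\newtheorem{lemma}{\scshape Lemma}
\theoremstyle{definition}
\newtheorem{definition}{\scshape Definition}
\newtheorem{remark}{\scshape Remark}

\def\p{\partial}
\def\hd{\bar\partial}
\def\ep{\varepsilon}
\def\op{{\Omega^p}}
\def\ow{{\Omega^w}}
\def\ov{{\Omega^v}}
\def\g{\Gamma}
\def\T{\mathbb T}
\def\R{\mathbb R}
\def\ddt{\frac{d}{dt}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Global existence and convergence to a uniform field for the interface problem between ideal magnetohydrodynamics and a resistive wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract.} {\small We first prove that smooth solutions exist for all positive time for the three dimensional incompressible MHD equations, without viscosity, resistivity or damping, near a uniform magnetic field crossing a horizontally periodic slab. The slab lies between a perfect conductor and a resistive solid wall, and energy is dissipated only in this wall. The admissible size of the perturbation tends to infinity with the strength of the field, so that large data are allowed when the field is strong. We then prove that the solution returns to the uniform state faster than any power of time. We assume that all field lines initially have the same Alfv\'en travel time, and we show that this is necessary for convergence to the uniform state.}

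\section{Introduction}

A conducting fluid is usually confined by solid walls which conduct electricity, but not perfectly. When the fluid is treated as ideal, this couples a conservative quasilinear system in the fluid with a parabolic equation in the solid. This is the resistive wall model of plasma physics \cite{Fr}. A similar mechanism has been proposed for the absorption of Alfv\'en waves of the Earth's core by the mantle \cite{SJ}. For viscous and resistive fluids, the analysis of magnetic transmission problems goes back to \cite{LS}; see \cite{BSW} for a recent contribution.

The first global results for ideal incompressible magnetohydrodynamics (MHD) near a uniform field were set in the whole space. Global existence for small localized perturbations was established in \cite{BSS}, and was revisited and extended in \cite{HXY}, \cite{CL}, \cite{WZ}. A two dimensional free boundary problem is treated in \cite{Cai}. These results rest on the fact that the two families of Alfv\'en waves escape to infinity in opposite directions, and then cease to interact. This mechanism is absent in a bounded region, where the waves are reflected and collide indefinitely.

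In slabs crossed by the field and in periodic boxes, global stability has been obtained when some dissipation acts throughout the fluid. Viscosity is used in \cite{TW}, resistivity in \cite{WX}, and one or the other in \cite{CZZ}. The result closest to ours is \cite{JJZ}, where the inviscid and non-resistive equations are solved globally in a horizontally periodic slab, after adding a friction term $-au$ to the momentum equation (see \cite{WWX} for the plane). Large data in a strong field are considered in \cite{Zh}, \cite{JJ}, \cite{JRZ}, again for dissipative fluids. To our knowledge, no global stability theorem for a uniform field was available in a bounded region for a fluid with no dissipation of its own.

The purpose of this paper is to prove such a theorem. The fluid obeys the ideal equations, and one of the two walls has an arbitrary positive resistivity $\eta$. For a transversal field of strength $\lambda$, we obtain global smooth solutions for perturbations of size $c\,\eta\sqrt{\log(2+\lambda/\eta)}$, and we prove their convergence to the uniform state. The Alfv\'en travel time along each field line is conserved by the flow. We assume that it is the same for all lines, which is exactly the condition under which such data converge to the uniform state.

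The Joule heating controls only the curl of the field in the wall. It does not control the field itself, even there, and it controls nothing directly in the fluid. We carry it into the fluid with a multiplier of Rellich type. Coutand \cite{Co} used the vertical derivative of the displacement as a multiplier for an undamped wave equation in a slab coupled to Navier--Stokes. It turns the Cauchy data supplied by the parabolic phase into bounds integrated in time, and the far boundary contributes with a good sign. Our Lemma \ref{l.mult} adapts this technique; the resulting functional is a weighted cross helicity, and a pressure has to be controlled as well. As for the linear heat--wave system \cite{ZZ}, the decay estimate loses derivatives. We compensate for this with two tiers of energies, following \cite{GT}.

The paper is organized as follows.

Section \ref{s.not} fixes the notations. Section \ref{s.desc} presents the equations, the conserved travel time, and a family of admissible data of arbitrary amplitude. Section \ref{s.res} contains the rescaled problem and the statements.

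In Section \ref{s.en}, we prove an energy inequality for the linearized problem. Its interface term is handled by an identity for the Maxwell stress in the wall. In Section \ref{s.vert}, we recover the pressure and the vertical derivatives. The estimate of highest order follows in Section \ref{s.top}.

Section \ref{s.cru} is the core of the proof: it transfers the dissipation from the wall to the fluid. It also shows that the velocity is damped more strongly than the magnetic field. In Section \ref{s.lyap}, we use this gain to build a Lyapunov functional which tolerates large data.

Local solutions are constructed in Section \ref{s.loc}. Theorems \ref{t.1} and \ref{t.2} are proved in Sections \ref{s.glob} and \ref{s.conv}.

\section{Notations}\label{s.not}

\subsection{Domains}

Let $L,d>0$ and $\T=(\R/L\mathbb Z)^2$. The plasma, the wall and the vacuum occupy
$$\op=\T\times(0,1)\,,\qquad \ow=\T\times(-d,0)\,,\qquad \ov=\T\times(-\infty,-d)\,,$$
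and $\Omega=\T\times(-\infty,1)$. The planes $x_3=1$, $x_3=0$ and $x_3=-d$ are called $\g_+$, $\g$ and $\g_-$. A jump across $\g$ or $\g_-$ is written $[f]$. A function is called smooth if it is $C^\infty$ up to the boundary in each region where it is defined.

\subsection{Derivatives and norms}

The subscript $h$ denotes the two horizontal components. We write $\hd^\alpha$ for derivatives in $(t,x_1,x_2)$, which we call tangential, and $\p^\gamma$ for derivatives in $(t,x_1,x_2,x_3)$. Horizontal Fourier coefficients are written $\hat f(k)$, with $k\in\frac{2\pi}{L}\mathbb Z^2$. At a fixed time, we set
$$\|f\|_X=\|f\|_{L^2(X)}\,,\qquad \|f\|=\|f\|_{\op}\,,\qquad |f|_n=\sum_{|\gamma|\le n}\|\p^\gamma f\|\,.$$
The Leray projector $\mathbb P$ is the orthogonal projection of $L^2(\op)$ on the divergence free fields tangent to $\p\op$. It is bounded on each $H^n(\op)$.

\subsection{Constants}

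We fix a vector $\beta=(\beta_1,\beta_2,1)$ and a number $\bar\ep>0$, both arbitrary. The parameter $\ep$ below lies in $(0,\bar\ep]$. The constants $C$, $c$, and those implied by $\lesssim$, may depend on $L,d,\beta,\bar\ep$ and on the order of differentiation. They do not depend on $\ep$, on time or on the solution, unless we say so.

\section{Description of the plasma--wall interaction problem, a conserved quantity and special data}\label{s.desc}

\subsection{The equations}

Let $\lambda>0$ and $\eta>0$. The velocity $u$, total pressure $p$, magnetic field $B$ and electric field $E$ are horizontally periodic and satisfy
\begin{subequations}\label{mhd}
\begin{alignat}{2}
u_t+u\cdot\nabla u+\nabla p=B\cdot\nabla B\,,\quad \dv u&=0\qquad&&\text{in }\op\,,\\
B_t+\curl E=0\,,\quad \dv B&=0&&\text{in }\op\cup\ow\,,\\
E+u\times B&=0&&\text{in }\op\,,\\
E-\eta\curl B&=0&&\text{in }\ow\,,\\
\curl B=0\,,\quad\dv B&=0&&\text{in }\ov\,,\quad B-\lambda\beta\in L^2(\ov)\,,\\
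u=0\,,\quad B_3&=\lambda&&\text{on }\g_+\,,\\
u_3=0\,,\quad [E_h]&=0&&\text{on }\g\,,\\
[B]&=0&&\text{on }\g\cup\g_-\,,
\end{alignat}
\end{subequations}
with $(u,B)=(u_0,B_0)$ at $t=0$. The uniform state is $(u,B)=(0,\lambda\beta)$.

\begin{remark}
The condition $u=0$ on $\g_+$ is not of viscous origin. An impermeable perfect conductor imposes $u_3=0$ and $E_h=0$, and these force $u=0$ when $B_3\neq0$. On $\g$ the fluid slips.
\end{remark}

\begin{definition}
Smooth data $(u_0,B_0)$ are \emph{compatible} if they are the constant term of a formal power series in $t$, with smooth coefficients, which solves \eqref{mhd}.
\end{definition}

This is the usual necessary condition for a solution to be smooth up to $t=0$.

\subsection{The Alfv\'en travel time}\label{ss.travel}

Assume that $B_3>0$ on $\overline{\op}$, so that each field line runs from $\g$ to $\g_+$. Define $\theta$ and the travel time $\Theta$ by
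\begin{equation}\label{theta}
B\cdot\nabla\theta=1\ \text{ in }\op\,,\qquad \theta=0\ \text{ on }\g\,,\qquad \Theta=\theta|_{\g_+}\,.
\end{equation}
Integrating $\dv(\theta B)=1$ shows that $\Theta$ has average $1/\lambda$. Hence $\Theta$ is constant if and only if $\Theta\equiv1/\lambda$.

For a smooth solution of \eqref{mhd}, we have $B_t+u\cdot\nabla B=B\cdot\nabla u$ in $\op$, which says that $\p_t+u\cdot\nabla$ commutes with $B\cdot\nabla$. Thus $\theta_t+u\cdot\nabla\theta$ is constant on field lines. It vanishes on $\g$, to which $u$ is tangent, and so it vanishes everywhere. Since $u=0$ on $\g_+$, we obtain
\begin{equation}\label{cons}
\Theta_t=0\,.
\end{equation}

\begin{remark}
Suppose that $B_0$ is the image of $\lambda\beta$ under a volume preserving diffeomorphism $X$ of $\overline\op$ which fixes $\g_+$ pointwise. Then $\lambda\theta=x_3\circ X^{-1}$, and $\Theta$ is constant. This covers all fields produced from the uniform one by an ideal displacement of the fluid.
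\end{remark}

\subsection{A family of compatible data of arbitrary amplitude}\label{ss.ex}

Let $\psi^\pm\in C_c^\infty(\op)$ have disjoint supports, and let $z^\pm=(-\p_2\psi^\pm,\p_1\psi^\pm,0)$, extended by zero. For small $t$, the fields
$$u=z^+(x+\lambda\beta t)+z^-(x-\lambda\beta t)\,,\qquad B=\lambda\beta+z^+(x+\lambda\beta t)-z^-(x-\lambda\beta t)$$
solve \eqref{mhd} with $p=0$. Their initial values are therefore compatible for all $\lambda$ and $\eta$. Their travel time is constant, since $B_3\equiv\lambda$. These formulas hold only until the packets meet each other or a wall.

\section{Rescaled formulation of the problem and statement of the results}\label{s.res}

\subsection{The problem as a linear system with a source}

We measure $u$ and $B$ in units of $\lambda$, $p$ and $E$ in units of $\lambda^2$, and time in units of $1/\lambda$. This replaces $(\lambda,\eta)$ by $(1,\ep)$, where
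$$\ep=\eta/\lambda\,.$$
These units are used from now on, except in Section \ref{ss.thm}. Let $b=B-\beta$ and $U=(u,b)$.

A \emph{source} is a pair $S=(F,G)$, with $F$ defined in $\op$, $G$ defined in $\op\cup\ow$, and $G=0$ on $\g_+$. We say that $U$ solves \eqref{lin} with source $S$ if, for some $p$ and $E$,
\begin{subequations}\label{lin}
\begin{alignat}{2}
u_t-\beta\cdot\nabla b+\nabla p=F\,,\quad\dv u&=0\qquad&&\text{in }\op\,,\label{lin.a}\\
b_t+\curl E=0\,,\quad\dv b&=0&&\text{in }\op\cup\ow\,,\label{lin.b}\\
E-\beta\times u&=G&&\text{in }\op\,,\label{lin.c}\\
E-\ep\curl b&=G&&\text{in }\ow\,,\label{lin.d}\\
\curl b=0\,,\quad \dv b&=0&&\text{in }\ov\,,\quad b\in L^2(\ov)\,,\label{lin.e}\\
u=0\,,\quad b_3&=0&&\text{on }\g_+\,,\\
u_3=0\,,\quad[E_h]&=0&&\text{on }\g\,,\\
[b]&=0&&\text{on }\g\cup\g_-\,.
\end{alignat}
\end{subequations}
This system commutes with $\hd$. It implies that $b_3$ has zero average on each horizontal plane, and that
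\begin{equation}\label{ind}
b_t-\beta\cdot\nabla u=-\curl G\quad\text{in }\op\,.
\end{equation}
Condition \eqref{lin.e} means that $\hat b(0,x_3)=0$ in $\ov$ and that
\begin{equation}\label{vac}
\hat b(k,x_3)=\Big(\frac{ik}{|k|},1\Big)\,\hat b_3(k,-d)\,e^{|k|(x_3+d)}\qquad(k\ne0,\ x_3\le-d)\,.
\end{equation}

For $U=(u,b)$ and $U'=(u',b')$, we define
$$Q(U,U')=\big(b\cdot\nabla b'-u\cdot\nabla u'\,,\ -1_{\op}\,u\times b'\big)\,,\qquad Q_{\bar U}U=Q(\bar U,U)+Q(U,\bar U)\,.$$
Then \eqref{mhd} is the system \eqref{lin} with source $Q(U,U)$. We call a smooth pair $\bar U=(\bar u,\bar b)$ on $\op$ \emph{admissible} if $\dv\bar u=0$, $\bar u_3=0$ on $\g$, and $\bar u=0$ on $\g_+$.

\subsection{Norms and local in time existence}

The norm in the plasma, the tangential energy and the dissipation are
\begin{equation*}
N_m=\|U\|_{H^m(\op)}\,,\qquad Y_m=\sum_{|\alpha|\le m}\big(\|\hd^\alpha u\|^2+\|\hd^\alpha b\|_\Omega^2\big)\,,\qquad D_m=\ep\sum_{|\alpha|\le m}\|\curl\hd^\alpha b\|_\ow^2\,.
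\end{equation*}
Sources are measured by $\|S\|_*=\|F\|+\|G\|_{H^1(\op)}+\|G\|_\ow$.

In the next statement, $\rho$ and $\rho_0$ are two positive constants, independent of $\ep$, which are fixed in Section \ref{s.vert}.

\begin{proposition}\label{p.loc}
Compatible data with $\|U(0)\|_{L^\infty(\op)}<\rho$ give rise to a unique smooth solution of \eqref{mhd} on some interval $[0,T]$. A smooth solution on a bounded interval $[0,T^*)$ which satisfies $N_3\le\rho_0$ extends smoothly beyond $T^*$.
\end{proposition}

\subsection{The main Theorems}\label{ss.thm}

We return for a moment to the original units. With $b_0=B_0-\lambda\beta$ and $\ep=\eta/\lambda$, the size of the data is
$$M_0=\|(u_0,b_0)\|_{H^{42}(\op)}+\sum_{i+j\le42}\|\nabla_h^i(\ep\Delta)^jb_0\|_{\ow}\,.$$
The last sum is at most $C\|b_0\|_{H^{84}(\ow)}$.

\begin{theorem}[Global in time existence]\label{t.1}
There are $c_0,C>0$, depending only on $L,d,\beta,\bar\ep$, with the following property. Let $\lambda,\eta>0$ satisfy $\eta/\lambda\le\bar\ep$, and suppose that
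\begin{enumerate}
\item the data $(u_0,B_0)$ are smooth and compatible;
\item their size satisfies
\begin{equation}\label{small}
M_0\le c_0\,\eta\,\sqrt{\log(2+\lambda/\eta)}\,;
\end{equation}
\item the travel time $\Theta$ of $B_0$ is constant.
\end{enumerate}
Then \eqref{mhd} has a unique smooth solution on $[0,\infty)$, and
\begin{equation}\label{rate}
\|(u,B-\lambda\beta)(t)\|_{H^3(\op)}+\|B(t)-\lambda\beta\|_{L^2(\Omega)}\le CM_0\,(1+\eta t)^{-3/2}\,.
\end{equation}
\end{theorem}

\begin{remark}
For $c_0$ small, \eqref{small} implies that the vertical component of $B_0$ is at least $\lambda/2$ in $\op$, so $\Theta$ is defined. For fixed $\eta$, the right side of \eqref{small} tends to infinity with $\lambda$. For instance, every pair $\psi^\pm$ of Section \ref{ss.ex}, however large, produces a global smooth solution when $\lambda$ is large enough.
\end{remark}

\begin{theorem}[Convergence to the uniform state]\label{t.2}\
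\begin{enumerate}
\item The solution of Theorem \ref{t.1} satisfies, for all integers $m,j\ge0$,
$$\lim_{t\to\infty}t^j\Big(\|u\|_{H^m(\op)}+\sum_{X\in\{\op,\ow,\ov\}}\|B-\lambda\beta\|_{H^m(X)}\Big)=0\,.$$
\item Conversely, suppose that a global smooth solution of \eqref{mhd} has $B_3>0$ on $\overline\op$ and that $B(t)\to\lambda\beta$ uniformly in $\op$. Then its initial travel time is constant.
\end{enumerate}
\end{theorem}

\begin{remark}
Convergence requires both the resistivity of the wall and the transversality of the field. If $\eta=0$, the energy is conserved. If the field is $(\lambda,0,0)$, the condition on the velocity at $\g_+$ becomes $u_3=0$, and each two dimensional Euler flow in the variables $(x_2,x_3)$ gives a solution without any current. We make no claim about global existence when $\Theta$ is not constant, and we have not tried to lower the index $42$.
\end{remark}

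\section{An energy inequality for the linearized problem}\label{s.en}

\subsection{The energy identity}

Let $U$ solve \eqref{lin} with source $(F,G)$. By \eqref{vac}, $b=\nabla\phi$ in $\ov$, with $\phi$ periodic and exponentially decaying. Hence
$$\int_\ov b\cdot b_t=\int_{\g_-}\phi\,\p_tb_3=-\int_{\g_-}\phi\,(\curl E)_3=-\int_{\g_-}(E\times b)_3\,.$$
In $\op$ and $\ow$ we have $b\cdot b_t=-E\cdot\curl b-\dv(E\times b)$. The flux $(E\times b)_3$ is continuous across $\g$ and vanishes on $\g_+$, so all boundary terms cancel in the sum over the three regions. We next use
\begin{equation}\label{vec}
(v\times w)\cdot\curl b=w\cdot(v\cdot\nabla b)-v\cdot(w\cdot\nabla b)\,,
\end{equation}
which gives $\int_\op(u\times\beta)\cdot\curl b=-\int_\op u\cdot(\beta\cdot\nabla b)$. Adding \eqref{lin.a} tested with $u$, we obtain
\begin{equation}\label{id}
\frac12\ddt Y_0+D_0=\int_\op F\cdot u-\int_{\op\cup\ow}G\cdot\curl b\,.
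\end{equation}

\subsection{Variable coefficients}

\begin{lemma}\label{l.en}
Let $\bar U$ be admissible and $a=\|\bar U\|_{W^{1,\infty}(\op)}$. If $U$ solves \eqref{lin} with source $Q_{\bar U}U+S$, then
\begin{equation}\label{en}
\ddt Y_0+D_0\le C\Big(a+\frac{a^2}\ep\Big)Y_0+C\|S\|_*Y_0^{1/2}+\frac C\ep\|S\|_*^2\,.
\end{equation}
\end{lemma}

\begin{proof}
The contribution of $Q_{\bar U}U$ to \eqref{id} is
$$I=\int_\op(\bar b\cdot\nabla b-\bar u\cdot\nabla u+b\cdot\nabla\bar b-u\cdot\nabla\bar u)\cdot u+(u\times\bar b+\bar u\times b)\cdot\curl b\,.$$
By \eqref{vec}, the terms $u\cdot(\bar b\cdot\nabla b)$ cancel. The fields $u$ and $\bar u$ are divergence free and tangent to $\p\op$, and $\dv b=0$. Integrating by parts therefore gives
$$I=\int_\op(b\cdot\nabla\bar b-u\cdot\nabla\bar u)\cdot u+(b\cdot\nabla\bar u-u\cdot\nabla\bar b)\cdot b\ +\int_\g b_3\,b\cdot\bar u\,.$$
The volume integral is bounded by $CaY_0$. The trace of $b$ in $L^2(\g)$ is not controlled by $Y_0$ and $D_0$, and so we treat the last term from the wall. Let $w(x)=(1+x_3/d)\,\bar u(x_h,0)$, which is horizontal and vanishes on $\g_-$. Integrating
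$$\dv\Big((b\cdot w)\,b-\frac12|b|^2w\Big)=w\cdot(\curl b\times b)+b\cdot(b\cdot\nabla w)-\frac12|b|^2\dv w$$
over $\ow$, we find
$$\Big|\int_\g b_3\,b\cdot\bar u\Big|\lesssim aY_0+aY_0^{1/2}(D_0/\ep)^{1/2}\,.$$

For the contribution of $S=(F,G)$, extend $G|_\op$ to $\tilde G\in H_0^1(\T\times(-d,1))$ with comparable norm. Since $b$ is continuous across $\g$,
$$\int_\op G\cdot\curl b=\int_{\op\cup\ow}b\cdot\curl\tilde G-\int_\ow\tilde G\cdot\curl b\,.$$
Thus $S$ contributes at most $C\|S\|_*\big(Y_0^{1/2}+(D_0/\ep)^{1/2}\big)$. Young's inequality gives \eqref{en}.
\end{proof}

\section{Estimates for the pressure and the vertical derivatives in terms of $Y_m$}\label{s.vert}

\subsection{One vertical derivative}

\begin{lemma}\label{l.vert}
If \eqref{lin.a}--\eqref{lin.c} hold in $\op$, with no boundary condition, then
\begin{equation}\label{vert}
\|\p_3U\|\le C_0\big(\|\hd U\|+\|F\|+\|\curl G\|\big)\,.
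\end{equation}
\end{lemma}

\begin{proof}
As $\beta_3=1$, equation \eqref{ind} bounds $\p_3u$. The relation $\dv b=0$ bounds $\p_3b_3$, and the third component of \eqref{lin.a} then bounds $\p_3p$.

We have $\Delta p=\dv F$. Write $p=p_1+p_2$, where $p_1\in H_0^1(\op)$, $\|\nabla p_1\|\le\|F\|$, and $p_2$ is harmonic. For $k\neq0$, $\hat p_2(k)$ is a combination of $\cosh(|k|y)$ and $\sinh(|k|y)$, with $y=x_3-\frac12$. These two functions are orthogonal on $|y|<\frac12$. Their $L^2$ norms are comparable, uniformly for $|k|\ge2\pi/L$, because $\cosh^2=1+\sinh^2$. Hence $\|\nabla_hp_2\|\lesssim\|\p_3p_2\|$, and so $\|\nabla p\|\lesssim\|\p_3p\|+\|F\|$. The horizontal part of \eqref{lin.a} now bounds $\p_3b_h$.
\end{proof}

We shall apply \eqref{vert} to $\p^\gamma U$. When the source is $Q_{\bar U}U$, the terms of $\p^\gamma F$ and $\p^\gamma\curl G$ which carry $|\gamma|+1$ derivatives of $U$ have total norm at most $C_1\|\bar U\|_{L^\infty}\|\nabla\p^\gamma U\|$, where $C_1$ does not depend on $\gamma$. The same is true for the source $Q(U,U)$, with $U$ in place of $\bar U$. We set
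$$\rho=\min\Big(\frac12,\frac1{2C_0C_1}\Big)\,.$$
If $\|\bar U\|_{L^\infty}\le\rho$, the vertical derivative in these terms is absorbed by the left side of \eqref{vert}, \emph{at every order}. We fix $\rho_0\in(0,1]$ such that $N_3\le\rho_0$ implies $\|U\|_{L^\infty(\op)}\le\rho/2$.

\subsection{Time derivatives, products, and all vertical derivatives}

\begin{lemma}\label{l.prod}
Let $U$ be a smooth solution of \eqref{mhd}. At each time when $N_3\le\rho_0$, and for each $n$,
\begin{align}
|U|_n&\lesssim N_n\,,\label{time}\\
\big\|\,|\p^\gamma U|\,|\p^{\gamma'}U|\,\big\|&\lesssim N_3N_n\qquad\text{if }|\gamma|,|\gamma'|\le n\,,\ |\gamma|+|\gamma'|\le n+1\,,\label{prod}\\
N_n^2&\lesssim Y_n\,.\label{full}
\end{align}
If moreover $n\ge1$ and $N_{n+2}\le1$, then
\begin{equation}\label{fast}
|u|_n\lesssim\|u\|_{H^n(\op)}+\|U_t\|_{H^{n-1}(\op)}\,.
\end{equation}
\end{lemma}

\begin{proof}
In $\op$ we have
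\begin{equation}\label{evol}
u_t=\mathbb P(B\cdot\nabla b-u\cdot\nabla u)\,,\qquad b_t=B\cdot\nabla u-u\cdot\nabla b\,.
\end{equation}
We prove \eqref{time} and \eqref{prod} together, by induction on the number $j$ of time derivatives. Suppose that $\|\p^\gamma U\|\lesssim N_{|\gamma|}$ whenever $\gamma$ contains at most $j$ time derivatives, which is clear for $j=0$. Take two such indices as in \eqref{prod}, with $|\gamma|\le|\gamma'|$.

If $|\gamma|\le1$, the embedding $H^2\subset L^\infty$ gives \eqref{prod}. If $|\gamma|=|\gamma'|=2$, then $n\ge3$, and we use $H^1\subset L^4$. In the remaining cases the product is bounded by $CN_{|\gamma|+2}N_{|\gamma'|}$. Both indices lie in $[3,n]$ and their sum is at most $n+3$, so interpolation gives \eqref{prod}. Applying $\p_t^j$ to \eqref{evol} and using \eqref{prod}, we obtain the induction hypothesis for $j+1$.

For \eqref{full}, let $n\ge1$ and apply \eqref{vert} to $\p^\gamma U$ with $|\gamma|=n-1$. The nonlinear terms with $n$ derivatives on one factor are absorbed as explained above. The others are bounded by \eqref{prod} with $n-1$ in place of $n$. Thus
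$$\|\p_3\p^\gamma U\|\lesssim\|\hd\p^\gamma U\|+N_{n-1}\,.$$
Induction on the number of vertical derivatives gives $N_n\lesssim Y_n^{1/2}+N_{n-1}$, and \eqref{full} follows.

Finally, if $N_{n+2}\le1$, all derivatives of $U$ of order at most $n$ are bounded in $L^\infty$ by \eqref{time}. Apply $\p_t^j$ to \eqref{evol}, with $1\le j\le n-1$. Each term has a factor differentiated in time, and we put the other factor in $L^\infty$. This gives
$$\|\p_t^{j+1}U\|_{H^{n-j-1}(\op)}\lesssim\sum_{i=1}^j\|\p_t^iU\|_{H^{n-i}(\op)}\,,$$
and \eqref{fast} follows by induction on $j$.
\end{proof}

\section{The estimate of highest order}\label{s.top}

\begin{proposition}\label{p.top}
A smooth solution of \eqref{mhd} with $N_3\le\rho_0$ satisfies, for each $m$,
\begin{equation}\label{top}
\ddt Y_m+D_m\le C\Big(N_3+\frac{N_3^2}\ep\Big)Y_m\,.
\end{equation}
\end{proposition}

\begin{proof}
The source of $U$ is $Q_{U/2}U$. For $1\le|\alpha|\le m$, the source of $\hd^\alpha U$ is $Q_U\hd^\alpha U+S_\alpha$, where
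$$S_\alpha=\sum_{0<\alpha'<\alpha}\binom{\alpha}{\alpha'}Q(\hd^{\alpha'}U,\hd^{\alpha-\alpha'}U)\,.$$
The norm $\|S_\alpha\|_*$ involves products with at most $m+1$ derivatives in all, and at most $m$ on each factor. By \eqref{prod} and \eqref{full}, $\|S_\alpha\|_*\lesssim N_3Y_m^{1/2}$. We apply Lemma \ref{l.en}, with $a\lesssim N_3$, and sum over $\alpha$.
\end{proof}

\section{The crucial transfer of dissipation from the wall to the plasma}\label{s.cru}

In Sections \ref{ss.tr}--\ref{ss.stat}, $U$ is a smooth solution of \eqref{lin} whose source $S=(F,G)$ satisfies $G=0$ in $\ow$.

\subsection{The trace of $U_t$ on $\g$}\label{ss.tr}

\begin{lemma}\label{l.tr}
We have $\|U_t\|_\g^2\lesssim\ep^{-1/2}D_3+\|S_t\|_*^2$.
\end{lemma}

\begin{proof}
In the wall, $E=\ep\curl b$ is divergence free, and hence $E_t=\ep\Delta E$. Let $f$ be $E$ or one of its first tangential derivatives. Since $\p_3^2f=\ep^{-1}f_t-\Delta_hf$, we have
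$$\|f\|_\ow\lesssim(\ep D_3)^{1/2}\,,\qquad\|\p_3^2f\|_\ow\lesssim\ep^{-1}(\ep D_3)^{1/2}\,.$$
The one dimensional inequality $|f(0)|^2+|f'(0)|^2\lesssim\|f\|_{L^2(-d,0)}^{1/2}\|f\|_{H^2(-d,0)}^{3/2}$ and H\"older's inequality in $x_h$ give
$$\|f\|_\g^2+\|\p_3f\|_\g^2\lesssim\ep^{-1/2}D_3\,,$$
the traces being taken from the wall. As $b$ is continuous, $b_t=-\curl E$ on $\g$ can be computed from the wall, and this bounds $\|b_t\|_\g$. As $E_h$ is continuous and $u_3=0$ on $\g$, \eqref{lin.c} gives $(-u_2,u_1)=E_h-G_h$ there, with $G$ taken from $\op$. This bounds $\|u_t\|_\g$.
\end{proof}

\subsection{A weighted cross helicity}

\begin{lemma}\label{l.mult}
There is a constant $\Lambda>1$ such that $H(U)=\int_\op(x_3-\Lambda)\,u_t\cdot b_t$ satisfies
\begin{equation}\label{mult}
\ddt H(U)+c\big(\|U_t\|^2+\|u\|^2\big)\le C\big(\ep^{-1/2}D_3+\|S\|_*^2+\|S_t\|_*^2\big)\,.
\end{equation}
\end{lemma}

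\begin{proof}
Let $v=u_t$, $w=b_t$ and $q=p_t$. In $\op$,
$$v_t=\beta\cdot\nabla w-\nabla q+F_t\,,\qquad w_t=\beta\cdot\nabla v-\curl G_t\,.$$
We test the first equation with $(x_3-\Lambda)w$ and the second with $(x_3-\Lambda)v$. Since $v=0$ and $w_3=0$ on $\g_+$,
\begin{align}
\ddt H(U)+\frac12\|U_t\|^2+\frac{\Lambda-1}2\|w\|_{\g_+}^2=\ &\frac\Lambda2\|U_t\|_\g^2+\int_\op qw_3-\Lambda\int_\g qw_3\nonumber\\
&+\int_\op(x_3-\Lambda)(F_t\cdot w-v\cdot\curl G_t)\,.\label{hel}
\end{align}
The horizontal averages of $w_3$ vanish, so we may replace $q$ here by its difference $q^\circ$ with its horizontal average.

Write $q=q_1+q_2$, with $\nabla q_1=(I-\mathbb P)F_t$. Since $v_3=0$ on $\p\op$, the function $q_2$ is harmonic and
$$\p_3q_2=\beta\cdot\nabla w_3=\dv_h(w_3\beta_h-w_h)\quad\text{on }\g\cup\g_+\,.$$
Call these Neumann data $n_0$ on $\g$ and $n_1$ on $\g_+$. For $k\ne0$,
$$\hat q_2(k,x_3)=\frac{\hat n_1\cosh(|k|x_3)-\hat n_0\cosh(|k|(1-x_3))}{|k|\sinh|k|}\,,$$
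and so $|\hat q_2(k,x_3)|\lesssim|\hat w(k,0)|+|\hat w(k,1)|$. Consequently
$$\|q^\circ\|^2+\|q^\circ\|_\g^2\le C_2\big(\|w\|_{\g_+}^2+\|w\|_\g^2+\|F_t\|^2\big)\,,$$
with $C_2$ independent of $\Lambda$. The two pressure terms of \eqref{hel} are at most
$$\frac18\|w\|^2+2\|q^\circ\|^2+2\|q^\circ\|_\g^2+\frac{\Lambda^2}8\|w\|_\g^2\,.$$
We choose $\Lambda=1+4C_2$, so that the trace on $\g_+$ is absorbed. The last integral of \eqref{hel} is at most $\frac18\|U_t\|^2+C\|S_t\|_*^2$. With Lemma \ref{l.tr}, this gives \eqref{mult} without the term $\|u\|^2$.

Finally, $u=0$ on $\g_+$. Integration along $\beta$ and \eqref{ind} yield $\|u\|\lesssim\|\beta\cdot\nabla u\|\lesssim\|b_t\|+\|S\|_*$.
\end{proof}

\subsection{The undifferentiated magnetic field}\label{ss.stat}

Define on $\T$ the average of $b_3$ along the unperturbed field lines,
$$\langle b_3\rangle(x_h)=\int_0^1b_3(x_h+s\beta_h,s)\,ds\,.$$

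\begin{lemma}\label{l.stat}
We have
\begin{equation}\label{stat}
\|b\|_\Omega^2\lesssim\ep^{-1}D_0+\|u_t\|^2+\|F\|^2+\big(\|\nabla b\|+\|u_t\|+\|F\|\big)\,\|\langle b_3\rangle\|_\T\,.
\end{equation}
\end{lemma}

\begin{proof}
In the whole of $\Omega$, let $\xi(x)=-\int_0^{1-x_3}b(x+s\beta)\,ds$. This field is bounded and $C^1$, it vanishes on $\g_+$, and $\beta\cdot\nabla\xi=b$. It is divergence free, because $\dv b=0$ in $\Omega$ and $b_3=0$ on $\g_+$. Hence $b=\curl(\xi\times\beta)$. Moreover
$$\|\xi\|_{\op\cup\ow}\lesssim\|b\|_\Omega\,,\qquad\xi_3=-\langle b_3\rangle\ \text{ on }\g\,.$$
With $\pi=p-\beta\cdot b$, equation \eqref{lin.a} reads $\beta\times\curl b=F-u_t-\nabla\pi$. The field $b$ is continuous in $\Omega$, curl free in $\ov$, and decays exponentially. Therefore
$$\|b\|_\Omega^2=\int_{\op\cup\ow}\xi\cdot(\beta\times\curl b)=\int_\ow\xi\cdot(\beta\times\curl b)+\int_\op\xi\cdot(F-u_t)-\int_\g\pi\,\langle b_3\rangle\,.$$
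As $\langle b_3\rangle$ has zero average, the last integral is bounded by $C\|\nabla\pi\|\,\|\langle b_3\rangle\|_\T$. We bound $\nabla\pi$ by the equation and apply Young's inequality.
\end{proof}

\subsection{Use of the constant travel time}

The next lemma shows that the last term of \eqref{stat} is cubic. It is the only estimate which uses the assumption on $\Theta$.

\begin{lemma}\label{l.avg}
Let $U$ be a smooth solution of \eqref{mhd} with $\Theta\equiv1$ and $N_{l+3}\le\rho_0$. Then $\|\langle\hd^\alpha b_3\rangle\|_\T\lesssim N_{l+3}^2$ for $|\alpha|\le l$.
\end{lemma}

\begin{proof}
Since $u_3=0$ on $\p\op$, we have $\langle\beta\cdot\nabla u_3\rangle=0$, and so $\langle\p_tb_3\rangle=\langle b\cdot\nabla u_3-u\cdot\nabla b_3\rangle$. With \eqref{prod}, this settles the case where $\alpha$ contains a time derivative.

For horizontal derivatives, let $\zeta=\theta-x_3$, with $\theta$ given by \eqref{theta}. Then
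$$\p_3\zeta+\frac{B_h}{B_3}\cdot\nabla_h\zeta=-\frac{b_3}{B_3}\,,\qquad\zeta=0\ \text{ on }\g\,.$$
Here $B_3\ge\frac12$ and $\|b\|_{C^{l+1}(\op)}\lesssim N_{l+3}\le1$. Differentiating horizontally and integrating along the characteristics, we get $|\nabla_h^j\zeta|\lesssim N_{l+3}$ for $j\le l+1$. The equation gives the same bound for $\nabla_h^j\p_3\zeta$ when $j\le l$.

Since $\Theta\equiv1$, $\zeta$ also vanishes on $\g_+$, and thus $\langle\beta\cdot\nabla\zeta\rangle=0$. From $b_3=-\beta\cdot\nabla\zeta-b\cdot\nabla\zeta$ we obtain $\langle b_3\rangle=-\langle b\cdot\nabla\zeta\rangle$, and the result follows.
\end{proof}

\section{A Lyapunov functional for the energies of lower order}\label{s.lyap}

Section \ref{s.cru} gives damping at the rate $\ep$ for $b$, and at the better rate $\ep^{1/2}$ for $u$. Every cubic term in the energy identity contains a factor $u$. This allows us to treat solutions of size $\ep^{5/6}$, which is much larger than $\ep$ when $\ep$ is small.

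\begin{proposition}\label{p.lyap}
For each $m\ge3$, there are $c_m>0$ and a functional $\mathcal L_m$, with $\frac12Y_m\le\mathcal L_m\le2Y_m$, such that each smooth solution of \eqref{mhd} with $\Theta\equiv1$ satisfies
\begin{equation}\label{lyap}
\ddt\mathcal L_m+c_m\,\ep\,Y_{m-3}\le0\qquad\text{whenever}\qquad N_{3m+6}\le c_m\,\ep^{5/6}\,.
\end{equation}
\end{proposition}

\begin{proof}
We take $c_m\bar\ep^{5/6}\le\rho_0$, so that Lemmas \ref{l.prod} and \ref{l.avg} apply. Let $S=(F,G)=Q(U,U)$, and set
$$Z=N_{3m+6}\,,\qquad\Sigma=\sum_{|\alpha|\le m-3}\big(\|\hd^\alpha U_t\|^2+\|\hd^\alpha u\|^2\big)\,,\qquad H_m=\sum_{|\alpha|\le m-3}H(\hd^\alpha U)\,.$$
The inequality $\|f\|_{H^n}\lesssim\|f\|^{2/3}\|f\|_{H^{3n}}^{1/3}$, together with \eqref{time} and \eqref{fast}, gives
\begin{equation}\label{interp}
N_{m+2}\lesssim N_0^{2/3}Z^{1/3}\,,\qquad|u|_m\lesssim\Sigma^{1/3}Z^{1/3}\,.
\end{equation}
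Since $N_0\le Z$, it follows that $N_{m+2}^3\lesssim N_0^2Z$ and $N_{m+2}^4\lesssim N_0^2Z^2$.

For $|\alpha|\le m$, Lemma \ref{l.prod} gives
$$\|\hd^\alpha S\|_*\lesssim N_{m+2}^2\,,\qquad\|\hd^\alpha G\|\lesssim|u|_mN_{m+2}\,,\qquad\|\curl\hd^\alpha b\|\lesssim N_{m+2}\,.$$
The identity \eqref{id} for $\hd^\alpha U$, and then \eqref{interp}, yield
\begin{equation}\label{A}
\ddt Y_m+2D_m\le C|u|_mN_{m+2}^2\le C\,\Sigma^{1/3}N_0^{4/3}Z\,.
\end{equation}
We next apply Lemma \ref{l.mult} to $\hd^\alpha U$ for $|\alpha|\le m-3$, and obtain
\begin{equation}\label{B}
\ddt H_m+c\,\Sigma\le C\big(\ep^{-1/2}D_m+N_0^2Z^2\big)\,.
\end{equation}
For the same $\alpha$ we apply Lemma \ref{l.stat}. By Lemma \ref{l.avg}, the last term of \eqref{stat} is at most $CN_{m+2}^3$. As $Z\le1$, we find
\begin{equation}\label{C}
\ep Y_{m-3}\le C\big(D_m+\ep\Sigma+\ep N_0^2Z\big)\,.
\end{equation}

Let $\mathcal L_m=Y_m+\kappa\,\ep^{1/2}H_m$. We have $|H_m|\lesssim Y_m$. We can thus fix $\kappa>0$, independent of $\ep$, such that $\frac12Y_m\le\mathcal L_m\le2Y_m$ and such that \eqref{A} and \eqref{B} give
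$$\ddt\mathcal L_m+D_m+c\,\ep^{1/2}\Sigma\le C\big(\Sigma^{1/3}N_0^{4/3}Z+\ep^{1/2}N_0^2Z^2\big)\,.$$
Set $\mathcal D=\ep^{1/2}\Sigma+\ep Y_{m-3}$. Then $\Sigma\le\ep^{-1/2}\mathcal D$ and $N_0^2\le\ep^{-1}\mathcal D$. Using \eqref{C} and $\ep\lesssim\ep^{1/2}$, we conclude that
$$\ddt\mathcal L_m+c\,\mathcal D\le C\big(\ep^{-5/6}Z+\ep^{-1/2}Z^2+Z\big)\mathcal D\,.$$
The right side is at most $\frac c2\mathcal D$ if $c_m$ is small enough, which proves \eqref{lyap}.
\end{proof}

We record the decay that follows. Suppose that the differential inequality in \eqref{lyap} holds on $[t_0,t_1]$ at the orders $m,m+3,\dots,m+3j$, and let $W(t)=1+\ep(t-t_0)$. Then, on this interval,
\begin{equation}\label{decay}
W^jY_m(t)+\ep\int_{t_0}^tW^jY_{m-3}\,ds\lesssim Y_{m+3j}(t_0)\,.
\end{equation}
For $j=0$ this is \eqref{lyap} integrated in time. For $j\ge1$ we have
$$\ddt(W^j\mathcal L_m)+c_m\ep W^jY_{m-3}\le2j\ep W^{j-1}Y_m\,,$$
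and the integral of the right side is bounded by \eqref{decay} for the pair $(j-1,m+3)$.

\section{Construction of local in time solutions}\label{s.loc}

We now prove Proposition \ref{p.loc}. In this Section $\ep$ is fixed, and constants may depend on it. A smooth function is called flat if all its derivatives vanish at $t=0$.

Regularity outside the plasma will always come from the following observation. In $\ow$, equations \eqref{lin.b} and \eqref{lin.d} express $\p_3b$ and $\p_3E_h$ through $G$ and tangential derivatives of $b$ and $E$, while $E_3=\ep(\p_1b_2-\p_2b_1)+G_3$. So if $G$ is smooth and all tangential derivatives of $b$ and $\curl b$ are square integrable in space and time, then $b$ and $E$ are smooth in $\ow$. By \eqref{vac}, $b$ is then smooth in $\ov$.

The proof has five steps. Steps 1 to 3 solve the linearized problem, Step 4 solves the nonlinear one, and Step 5 treats uniqueness and continuation.

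\medskip
\noindent{\bf Step 1. Constant coefficients and a single frequency.}

Let $\tau=\mu+i\omega$ with $\mu>0$. We solve \eqref{lin} for a source and unknowns of the form $f(x_3)e^{\tau t+ik\cdot x_h}$.

Let first $k\ne0$. On $(0,1)$, equations \eqref{lin.a}, $\dv b=0$ and the horizontal part of \eqref{ind} form a first order differential system, solved for the derivatives of the seven unknowns $(u,b,p)$. On $(-d,0)$ we define $b_3=-\tau^{-1}(\curl E)_3$ and $E_3=\ep(\curl b)_3+G_3$. The horizontal parts of \eqref{lin.b} and \eqref{lin.d} then form such a system for the four unknowns $(b_h,E_h)$. We impose the eleven conditions
$$u=0\,,\ b_3=0\ \text{ at }1\,;\qquad u_3=0\,,\ [b_h]=[E_h]=0\ \text{ at }0\,;\qquad b_h=\frac{ik}{|k|}b_3\ \text{ at }-d\,.$$
The rest of \eqref{lin} follows from these. Indeed, on $(0,1)$ the field $\tau b+\curl E$ is divergence free and has no horizontal part. Its third component is thus constant, and it vanishes at $x_3=1$. Then $[E_h]=0$ gives $[b_3]=0$. In the wall, $\tau b=-\curl E$ is divergence free. In $\ov$ we use \eqref{vac}.

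For $k=0$ we take $u_3=b_3=0$ and $\p_3p=F_3$. There remain eight unknowns, namely $(u_h,b_h)$ on $(0,1)$ and $(b_h,E_h)$ on $(-d,0)$. There are also eight conditions: $u_h(1)=0$, $[b_h]=[E_h]=0$ and $b_h(-d)=0$.

In both cases the problem reduces to a square linear system. For a zero source, the Hermitian form of \eqref{id} gives $\mu Y_0+D_0=0$, and all the unknowns vanish. The problem is therefore uniquely solvable. For $m\ge1$, its solution operator maps $(F,G)\in H^{m-1}\times H^m$ to $U\in H^m(0,1)$, and depends continuously on $\omega$.

\medskip
\noindent{\bf Step 2. A tame estimate for the linearized problem.}

Fix $T>0$. Let $\mathcal S$ be the space of smooth flat sources on $[0,T]$. We write $\|\cdot\|_{(m)}$ for the $H^m$ norm on $(0,T)\times\op$; for $G$ it also includes the $H^m$ norm on $(0,T)\times\ow$. Let $\bar U$ be admissible on $[0,T]$, with $\sup|\bar U|<\rho$ and $\|\bar U\|_{C^4}\le R$. We claim that a smooth flat solution of \eqref{lin} with source $Q_{\bar U}U+S$, where $S\in\mathcal S$, satisfies
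\begin{equation}\label{tame}
\|U\|_{(m)}\le C_{m,R}\big(\|S\|_{(m+1)}+\|\bar U\|_{(m+1)}\|S\|_{(4)}\big)\,.
\end{equation}

Extend $U$ by zero to $t<0$, and extend $\bar U$ by Seeley's operator \cite{Se}. Let $\|\cdot\|_{(m),t}$ be the $H^m$ norm on $(-1,t)\times\op$. We apply Lemma \ref{l.en} to $\hd^\alpha U$ for $|\alpha|\le m$. The commutators, measured in $\|\cdot\|_*$, involve products $\p^\gamma\bar U\,\p^{\gamma'}U$ with $|\gamma|\ge1$ and $|\gamma|+|\gamma'|\le m+1$. By Moser's product inequality, their norms in $L^2((-1,t)\times\op)$ are at most
\begin{equation}\label{moser}
C\big(R\,\|U\|_{(m),t}+\|\bar U\|_{(m+1)}\|U\|_{L^\infty}\big)\,,
\end{equation}
uniformly for $t\in[0,T]$. With $A=\|S\|_{(m+1)}+\|\bar U\|_{(m+1)}\|U\|_{L^\infty}$, we obtain
\begin{equation}\label{e1}
Y_m(t)+\int_0^tD_m\lesssim\int_0^tY_m+\|U\|_{(m),t}^2+A^2\,.
\end{equation}
We next apply Lemma \ref{l.vert} to $\p^\gamma U$ with $|\gamma|=m-1$. The principal terms are absorbed since $|\bar U|<\rho$. The other products are bounded by \eqref{moser} with $m-1$ in place of $m$. By induction on the number of vertical derivatives, and then on $m$,
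\begin{equation}\label{e2}
\|U\|_{(m),t}^2\lesssim\int_0^tY_m+A^2\,.
\end{equation}
Gronwall's lemma gives $\|U\|_{(m)}\lesssim A$. For $m=3$ we may instead put all derivatives of $\bar U$ in $L^\infty$, which removes the second term of $A$. Hence $\|U\|_{L^\infty}\lesssim\|U\|_{(3)}\lesssim\|S\|_{(4)}$, and \eqref{tame} follows.

\medskip
\noindent{\bf Step 3. Existence for the linearized problem.}

We show that the solution considered in Step 2 exists. Extend $\bar U$ and $S$ to $t\in\R$, smoothly and with compact support in time. We can arrange that $\bar U$ stays admissible, $\sup|\bar U|<\rho$, $G=0$ on $\g_+$, and $S=0$ for $t<0$.

Fix $m\ge3$. In this step, all Sobolev spaces are taken in space and time, for the measure $e^{-2\mu t}\,dt\,dx$ with $t\in\R$. Let $\Pi_\nu=e^{\mu t}P_\nu e^{-\mu t}$, where $P_\nu$ is the Fourier cutoff to $|\omega|+|k|\le\nu$ in $(t,x_h)$. This is an orthogonal projection which commutes with all derivatives, and $\hd$ is bounded on its range.

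Let $\mathcal S_\nu$ be the Banach space of sources $S'=\Pi_\nu S'$ in $H^{m-1}\times H^m$. By Step 1 and Plancherel's theorem, \eqref{lin} has a bounded solution operator $\mathcal T_\nu:\mathcal S_\nu\to H^m(\R\times\op)$, with values in the range of $\Pi_\nu$. Thus $K=\Pi_\nu Q_{\bar U}\mathcal T_\nu$ is bounded on $\mathcal S_\nu$.

Suppose that $(I-rK)S'=S''$, with $r\in[0,1]$. Then $U=\mathcal T_\nu S'$ has source $r\Pi_\nu Q_{\bar U}U+S''$. We repeat Step 2 with the weight $e^{-2\mu t}$, putting all derivatives of $\bar U$ in $L^\infty$. Since $\Pi_\nu U=U$, the projection disappears from \eqref{id} after integration in time. Having norm one, it does not affect the use of \eqref{vert}. The inequalities \eqref{e1} and \eqref{e2} become
\begin{align*}
\int_\R e^{-2\mu t}(2\mu Y_m+D_m)&\le C\Big(\int_\R e^{-2\mu t}Y_m+\|U\|_{H^m}^2+A''^2\Big)\,,\\
\|U\|_{H^m}^2&\le C\Big(\int_\R e^{-2\mu t}Y_m+A''^2\Big)\,,
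\end{align*}
where
$$A''^2=\|S''\|_{H^{m-1}\times H^m}^2+\sum_{|\alpha|\le m}\int_\R e^{-2\mu t}\|\hd^\alpha S''\|_*^2\,.$$
The constant $C$ depends on $m$ and $\bar U$, but not on $\mu$, $\nu$ or $r$. Fixing $\mu$ large, we get
\begin{equation}\label{unif}
\|U\|_{H^m}^2+\int_\R e^{-2\mu t}(Y_m+D_m)\le CA''^2\,.
\end{equation}
We have $A''\le C_\nu\|S''\|_{\mathcal S_\nu}$ and $S'=S''+r\Pi_\nu Q_{\bar U}U$. So $I-rK$ is bounded below, uniformly in $r$, and $I-K$ is invertible by the method of continuity.

Take $S''=\Pi_\nu S$. Then $A''$ is bounded independently of $\nu$. By \eqref{unif}, a subsequence converges weakly, as $\nu\to\infty$, to a solution $U$ with source $Q_{\bar U}U+S$. This solution is in $H^m$ in the plasma, and $b$ and $E_h$ are in $H^1$ in the wall, which is enough for Lemma \ref{l.en}. For $s<t\le0$, that lemma gives $Y_0(t)\le e^{C(t-s)}Y_0(s)$, while \eqref{unif} gives $Y_0(s)=O(e^{2\mu s})$. We may assume that $2\mu>C$, and letting $s\to-\infty$ shows that $U=0$ for $t\le0$.

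By Lemma \ref{l.en} again, a solution vanishing for $t\le0$ is unique. Hence $U$ does not depend on $m$, and it is smooth and flat. We denote by $\mathcal TS$ the solution obtained for $\bar U=0$.

\medskip
\noindent{\bf Step 4. The nonlinear problem.}

Let $\sum_j\frac{t^j}{j!}(u_j,b_j,p_j,E_j)$ be the formal solution given by compatibility, so that $b_{j+1}=-\curl E_j$. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. Put $\chi_0=1$ and $\chi_j(t)=\chi(\mu_jt)\,t^j/j!$ for $j\ge1$. As in Borel's lemma, if $\mu_j\to\infty$ fast enough, the series
$$(u^a,b^a,p^a)=\sum_{j\ge0}\chi_j\,(u_j,b_j,p_j)\,,\qquad E^a=\sum_{j\ge0}\chi_{j+1}'\,E_j$$
converge in $C^\infty$. They satisfy \eqref{lin.b}, \eqref{lin.e}, $\dv u^a=0$ and the boundary conditions exactly, and $E^a=0$ on $\g_+$. So $U^a=(u^a,b^a)$ solves \eqref{lin} with a source $S^a$, defined by \eqref{lin.a}, \eqref{lin.c} and \eqref{lin.d}. The residual $S^r=Q(U^a,U^a)-S^a$ is flat. We choose $T$ such that $\sup|U^a|<\rho$ on $[0,T]\times\op$.

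We use the Nash--Moser theorem in the following form \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. \emph{Let $\Phi$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. Suppose that $D\Phi(S)$ is invertible at every point, and that $(S,S')\mapsto D\Phi(S)^{-1}S'$ is continuous and satisfies tame estimates. Then $\Phi$ is locally invertible.}

The space $\mathcal S$, graded by $\|\cdot\|_{(m)}$, is tame. Indeed, Seeley's operator makes it a tame direct summand of a space of smooth functions on a torus. To project onto it, one subtracts the Seeley extension of the restriction to $t\le0$, restricts, and replaces $G$ by $G-x_3G|_{\g_+}$ in $\op$. Define on $\mathcal S$
$$\Phi(S)=S-Q(U^a+\mathcal TS,U^a+\mathcal TS)+Q(U^a,U^a)\,.$$
By \eqref{tame}, $\Phi$ is a smooth tame map into $\mathcal S$, and $\Phi(0)=0$. We have $D\Phi(S)=I-Q_{\bar U}\mathcal T$, with $\bar U=U^a+\mathcal TS$. For $S$ near $0$, Steps 2 and 3 apply to $\bar U$. They show that $D\Phi(S)$ is invertible, with
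$$D\Phi(S)^{-1}S'=S'+Q_{\bar U}U\,,$$
where $U$ is the flat solution with source $Q_{\bar U}U+S'$. This inverse is tame by \eqref{tame}. It is continuous in $(S,S')$ by \eqref{tame} applied to the difference of two solutions.

The image of $\Phi$ therefore contains a neighbourhood of $0$. Since $S^r$ is flat, $\chi(t/\kappa)S^r\to0$ in $\mathcal S$ as $\kappa\to0$. Hence $\Phi(S)=\chi(t/\kappa)S^r$ has a solution for some $\kappa>0$. The source of $U=U^a+\mathcal TS$ is $S^a+S$, which equals $Q(U,U)$ as long as $\chi(t/\kappa)=1$. This is a local solution of \eqref{mhd}, and it has the prescribed Taylor series at $t=0$.

\medskip
\noindent{\bf Step 5. Uniqueness and continuation.}

The difference of two solutions $U$ and $U'$ has source $Q_{(U+U')/2}(U-U')$. Uniqueness follows from Lemma \ref{l.en}.

Suppose that $N_3\le\rho_0$ on $[0,T^*)$, with $T^*<\infty$. By Proposition \ref{p.top}, each $Y_m$ is bounded and each $D_m$ is integrable on this interval. By Lemma \ref{l.prod} and the observation opening this Section, the solution is smooth up to $T^*$ (we normalize $p$ to have zero average). Its Taylor series at $T^*$ shows that $U(T^*)$ is compatible, and $|U(T^*)|\le\rho/2$ in $\op$. Step 4 provides a continuation with the same Taylor series. This proves Proposition \ref{p.loc}.\qed

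\section{Existence for all positive time}\label{s.glob}

We prove Theorem \ref{t.1}. In rescaled units, the size of the data is $\delta=M_0/\lambda$, and \eqref{small} reads
\begin{equation}\label{delta}
\delta\le c_0\,\ep\sqrt\ell\,,\qquad\ell=\log(2+1/\ep)\,.
\end{equation}
Let $c_*=\min(c_3,c_6,c_9,c_{12})$, with the constants of Proposition \ref{p.lyap}. We recall that $c_*\ep^{5/6}\le\rho_0$. For $c_0$ small, we have $N_{42}(0)\le\delta\le\frac12c_*\ep^{5/6}$, and Proposition \ref{p.loc} gives a local solution.

We first check that
\begin{equation}\label{init}
Y_{42}(0)\lesssim\delta^2\,.
\end{equation}
In $\op$ this is \eqref{time}. In $\ow$ it follows from $\p_t^jb=(\ep\Delta)^jb$. In $\ov$, formula \eqref{vac} and the normal trace theorem for divergence free fields give
$$\|\hd^\alpha b\|_\ov\lesssim\|\hd^\alpha b_3\|_{H^{-1/2}(\g_-)}\lesssim\|\hd^\alpha b\|_\ow\,.$$

Consider now any interval $[0,T]$ on which the solution exists and
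\begin{equation}\label{boot}
N_{42}\le c_*\,\ep^{5/6}\,.
\end{equation}
On this interval $B_3\ge\frac12$ in $\op$, and so $\Theta\equiv1$ by \eqref{cons}. Proposition \ref{p.lyap} applies at the orders $3,6,9,12$. From \eqref{full}, \eqref{init}, and \eqref{decay} with $m=j=3$, we obtain
\begin{equation}\label{low}
N_3^2(t)\lesssim Y_3(t)\lesssim\delta^2(1+\ep t)^{-3}\,.
\end{equation}
By \eqref{delta}, it follows that for $c_0\le1$
\begin{equation}\label{int}
\int_0^T\Big(N_3+\frac{N_3^2}\ep\Big)dt\lesssim\frac\delta\ep+\frac{\delta^2}{\ep^2}\lesssim c_0\,\ell\,.
\end{equation}
We insert this in Proposition \ref{p.top} with $m=42$. With \eqref{full} and \eqref{init}, Gronwall's lemma gives
$$N_{42}(t)\le C\delta\,e^{Cc_0\ell}\le Cc_0\,\ep^{5/6}\cdot\ep^{1/6}\sqrt\ell\,(2+1/\ep)^{Cc_0}\,.$$
If $Cc_0\le\frac1{12}$, the factor $\ep^{1/6}\sqrt\ell\,(2+1/\ep)^{Cc_0}$ is bounded on $(0,\bar\ep]$ by a constant depending only on $\bar\ep$. After decreasing $c_0$, independently of $\ep$ and $T$, we therefore have $N_{42}\le\frac12c_*\ep^{5/6}$ on $[0,T]$.

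By continuity, \eqref{boot} holds on the whole maximal interval of existence. In particular $N_3\le\rho_0$ there, and this interval is $[0,\infty)$ by Proposition \ref{p.loc}. In the original units, \eqref{low} is \eqref{rate}. Theorem \ref{t.1} is proved.\qed

\section{Convergence in large time towards the uniform state}\label{s.conv}

We prove Theorem \ref{t.2}. Constants may now depend on $\ep$ and on the solution.

\subsection{Decay of all derivatives}

The bound \eqref{int} holds with $T=\infty$. By Proposition \ref{p.top} and \eqref{full}, each $N_n$ is bounded on $[0,\infty)$. Since $N_0\to0$ by \eqref{low}, interpolation shows that each $N_n$ tends to zero.

Given $m\ge3$ and $j$, there is thus a time $t_0$ after which \eqref{lyap} applies at the orders $m,m+3,\dots,m+3j$. Then \eqref{decay} gives $Y_m(t)=O(t^{-j})$. As $m$ and $j$ are arbitrary, \eqref{full} yields the stated decay in $\op$.

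In $\ow$, the relation $\p_3^2b=\ep^{-1}b_t-\Delta_hb$ reduces vertical derivatives of even order to tangential ones, and those of odd order follow by interpolation. In $\ov$, vertical derivatives are controlled by horizontal ones, by \eqref{vac}. This proves the first assertion.

\subsection{Necessity of the condition on the travel time}

We use the original units. Along a field line parametrized by $x_3$, definition \eqref{theta} gives $\Theta=\int_0^1B_3^{-1}\,dx_3$. If $B(t)\to\lambda\beta$ uniformly in $\op$, then $\Theta(t)\to1/\lambda$ uniformly on $\g_+$. By \eqref{cons}, $\Theta$ does not depend on time, and so $\Theta(0)\equiv1/\lambda$. Theorem \ref{t.2} is proved.\qed

\begin{thebibliography}{99}
\small

\bibitem{BSS} C. Bardos, C. Sulem and P.-L. Sulem, Longtime dynamics of a conductive fluid in the presence of a strong magnetic field, \emph{Trans. Amer. Math. Soc.} 305 (1988), 175--191.

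\bibitem{BSW} J. Bedrossian, T. Schang and F. Weber, Existence of solutions for a model of the Earth's magnetic field, arXiv:2605.21786.

\bibitem{Cai} Y. Cai, Global nonlinear stability of the plasma-vacuum free boundary problem for the 2D ideal incompressible MHD, arXiv:2609.10009.

\bibitem{CL} Y. Cai and Z. Lei, Global well-posedness of the incompressible magnetohydrodynamics, \emph{Arch. Ration. Mech. Anal.} 228 (2018), 969--993.

\bibitem{CZZ} W. Chen, Z. Zhang and J. Zhou, Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain, \emph{Sci. China Math.} 65 (2022), 309--318.

\bibitem{Co} D. Coutand, Global existence and convergence near equilibrium for the moving interface problem between Navier-Stokes and the linear wave equation, arXiv:2409.20468.

\bibitem{Fr} J. P. Freidberg, \emph{Ideal MHD}, Cambridge University Press, 2014.

\bibitem{GT} Y. Guo and I. Tice, Almost exponential decay of periodic viscous surface waves without surface tension, \emph{Arch. Ration. Mech. Anal.} 207 (2013), 459--531.

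\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.} 7 (1982), 65--222.

\bibitem{HXY} L.-B. He, L. Xu and P. Yu, On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves, \emph{Ann. PDE} 4 (2018), Paper No. 5.

\bibitem{JJ} F. Jiang and S. Jiang, On magnetic inhibition theory in non-resistive magnetohydrodynamic fluids: existence of solutions in some classes of large data, arXiv:2111.09670.

\bibitem{JJZ} F. Jiang, S. Jiang and Y. Zhao, Global solutions of three-dimensional inviscid MHD fluids with velocity damping in horizontally periodic domains, arXiv:2105.06080.

\bibitem{JRZ} F. Jiang, X. Ren and Y. Zhou, On global-in-time solutions of incompressible MHD equations with small Alfv\'en numbers, arXiv:2604.23735.

\bibitem{LS} O. A. Ladyzhenskaya and V. A. Solonnikov, Solution of some non-stationary problems of magnetohydrodynamics for a viscous incompressible fluid, \emph{Trudy Mat. Inst. Steklov.} 59 (1960), 115--173.

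\bibitem{SJ} N. Schaeffer and D. Jault, Electrical conductivity of the lowermost mantle explains absorption of core torsional waves at the equator, \emph{Geophys. Res. Lett.} 43 (2016), 4922--4928.

\bibitem{Se} R. T. Seeley, Extension of $C^\infty$ functions defined in a half space, \emph{Proc. Amer. Math. Soc.} 15 (1964), 625--626.

\bibitem{TW} Z. Tan and Y. Wang, Global well-posedness of an initial-boundary value problem for viscous non-resistive MHD systems, \emph{SIAM J. Math. Anal.} 50 (2018), 1432--1470.

\bibitem{WX} Y. Wang and Z. Xin, Global well-posedness of free interface problems for the incompressible inviscid resistive MHD, \emph{Comm. Math. Phys.} 388 (2021), 1323--1401.

\bibitem{WZ} D. Wei and Z. Zhang, Global well-posedness of the MHD equations in a homogeneous magnetic field, \emph{Anal. PDE} 10 (2017), 1361--1406.

\bibitem{WWX} J. Wu, Y. Wu and X. Xu, Global small solution to the 2D MHD system with a velocity damping term, \emph{SIAM J. Math. Anal.} 47 (2015), 2630--2656.

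\bibitem{Zh} T. Zhang, Global solutions to the 2D viscous, non-resistive MHD system with large background magnetic field, \emph{J. Differential Equations} 260 (2016), 5450--5480.

\bibitem{ZZ} X. Zhang and E. Zuazua, Long-time behavior of a coupled heat-wave system arising in fluid-structure interaction, \emph{Arch. Ration. Mech. Anal.} 184 (2007), 49--120.

\end{thebibliography}
\end{document}
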